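\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\st}{\mathcal{S}^{\mathrm{st}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xirr}{\mathcal{X}^{\mathrm{irr}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\St}{\mathrm{St}}
\newcommand{\inv}{\mathrm{inv}}
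\newcommand{\ra}{\longrightarrow}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}

\title[On freeness of Kauffman bracket skein modules]{On freeness of the Kauffman bracket skein module of homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kirby problem 1.92(E) predicts that the Kauffman bracket skein module $\Sk(M)$ of a $3$-manifold without closed essential surfaces has no torsion over $\Z[A^{\pm1}]$. For $M$ an integral homology sphere, we prove that $\Sk(M)$ is free as soon as it is finitely generated. Without assuming finite generation, we show that if $M$ contains no essential surface, then the completion of $\Sk(M)$ at every maximal ideal of $\Z[A^{\pm1}]$ is free. In both cases the rank is the number of $\SL(\C)$-characters of $M$, counted with multiplicity. These results follow from a computation of the skein module at every root of unity, over fields of every characteristic.
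\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
This paper is about ruling out torsion in the following invariant, due to Przytycki \cite{Prz} and Turaev \cite{Tur}.

\begin{definition}
Let $M$ be a compact oriented $3$-manifold. Its Kauffman bracket skein module $\Sk(M)$ is the $\Z[A^{\pm1}]$-module with one generator for each isotopy class of framed links in $M$, and with the local relations
$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=(-A^2-A^{-2})L.$$
\end{definition}

If $\zeta$ is a unit of a commutative ring $k$, we write $\Sk_\zeta(M,k)$ for the specialization of $\Sk(M)$ at $A=\zeta$. We denote by $\X(M)$ the $\SL(\C)$-character scheme of $M$, and we set
$$d(M)=\dim_\C\C[\X(M)].$$
By \cite{Bul,PS}, this is also the dimension of $\Sk_{-1}(M,\C)$. Throughout, a \emph{homology sphere} is a closed oriented $3$-manifold with the integral homology of $S^3$.

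For closed manifolds, the conjectured relation between skein modules and surfaces reads as follows.

\begin{conjecture}\label{conj:main}\cite{Kirby,DKS2}
For a closed oriented $3$-manifold $M$, these three conditions are equivalent:
\begin{itemize}
\item[(1)] $M$ contains no two-sided essential surface (spheres included).
\item[(2)] $\Sk(M)$ is torsion-free.
\item[(3)] $\Sk(M)$ is finitely generated over $\Z[A^{\pm1}]$.
\end{itemize}
\end{conjecture}

Belletti and Detcherry \cite{BD24} studied $(2)\Rightarrow(1)$, and showed that a large character variety forces torsion. We are interested in the opposite problem: showing that there is no torsion when the character variety is small. Our first result is the implication $(3)\Rightarrow(2)$ for homology spheres, in a strong form.

\begin{theorem}\label{thm:free}
Let $M$ be a homology sphere. Then $\Sk(M)$ is finitely generated over $\Z[A^{\pm1}]$ if and only if it is free. In that case its rank is $d(M)$.
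\end{theorem}

Thus, for homology spheres, the torsion conjecture $(1)\Rightarrow(2)$ is a consequence of the finite generation conjecture $(1)\Rightarrow(3)$ of Detcherry, Kalfagianni and Sikora. Our second result proves $(1)\Rightarrow(2)$ and $(1)\Rightarrow(3)$ after completion.

\begin{theorem}\label{thm:completion}
Let $M$ be a homology sphere satisfying (1) or (3). For every maximal ideal $\fm$ of $\Z[A^{\pm1}]$, the module $\varprojlim_j\Sk(M)/\fm^j\Sk(M)$ is free of rank $d(M)$ over the $\fm$-adic completion of $\Z[A^{\pm1}]$. In particular, every torsion element of $\Sk(M)$ belongs to $\fm^j\Sk(M)$ for all $\fm$ and all $j$.
\end{theorem}

Both theorems are deduced from the following computation.

\begin{theorem}\label{thm:dimension}
Let $M$ be a homology sphere satisfying (1) or (3). Then for every field $k$ and every root of unity $\zeta\in k$,
$$\dim_k\Sk_\zeta(M,k)=d(M).$$
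\end{theorem}

These results fall short of $(1)\Rightarrow(2)$ itself. We treat only homology spheres, and unless $\Sk(M)$ is finitely generated we do not exclude torsion that vanishes in every completion.

The closest earlier results are in characteristic $0$. In \cite{DKS}, the rank of a tame skein module is bounded below by the number of characters and above by $d(M)$. At complex roots of unity of order $2$ mod $4$, the contribution of an isolated irreducible character was computed by Farajzadeh-Tehrani, Frohman and Kania-Bartoszynska \cite{FFK} and by Kitaeff \cite{Kit}, who also conjectured that a central character of a rational homology sphere contributes one dimension. Detcherry \cite{Det26} proved this for roots of order $2p$ with $p$ a large prime, and showed that the rank of $\Sk(M)$ is at least $d(M)$ whenever $d(M)$ is finite. Gunningham and Safronov \cite{GS} showed that the completion over $\C[[\hbar]]$ is free when the character stack is finite and smooth.

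The residue fields of $\Z[A^{\pm1}]$ at maximal ideals are finite, and $A$ can have any order in them. Freeness over this ring therefore requires all orders and all characteristics. We use two tools that are insensitive to both.

At an irreducible character, we follow the strategy of \cite{FFK,Kit}, which rests on the Azumaya theorem of Ganev, Jordan and Safronov \cite{GJS}. As in \cite{GJS}, we obtain the Azumaya property by Hamiltonian reduction. The exactness needed for this comes here from an explicit skein, a knot colored by the Steinberg module.

At the trivial character, we resolve the handle slide relations by a finite complex. It is built from the resolution of the counit of quantum $\SL$ found by Bichon \cite{Bic}, following Collins, H\"artel and Thom \cite{CHT}.

\textbf{Structure of the paper:} In Section \ref{sec:characters} we show that the number of characters of $M$ does not depend on the characteristic. Section \ref{sec:stated} sets up stated skein algebras at a root of unity. We compute the contribution of an irreducible character in Section \ref{sec:irreducible} and that of the trivial character in Section \ref{sec:trivial}. The three theorems are proved in Section \ref{sec:proofs}.

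\section{Characters of homology spheres in arbitrary characteristic}
\label{sec:characters}
From now on, $M$ is a homology sphere satisfying (1) or (3), and $\Gamma=\pi_1(M)$. We fix a Heegaard splitting $M=H_1\cup_\Sigma H_2$ of genus $g\geq2$.

\begin{lemma}\label{lem:perfect}
Let $k$ be an algebraically closed field.
\begin{itemize}
\item[(a)] The map $\Hom(\Gamma,\SL)\to\Hom(\Gamma,\PGL)$ is an isomorphism of schemes.
\item[(b)] A non-trivial representation $\rho:\Gamma\to\SL(k)$ is irreducible, and $\tr\rho(\gamma)\neq\pm2$ for some $\gamma$. Moreover $H^0(\Gamma,\mathfrak{pgl}_2)=0$, and the image of $\rho$ in $\PGL(k)$ has trivial scheme-theoretic centralizer.
\end{itemize}
\end{lemma}
\begin{proof}
We have $H_1(\Gamma,\Z)=H_2(\Gamma,\Z)=0$, so every central extension of $\Gamma$ has a unique splitting. This gives (a).

A reducible representation has solvable image, hence is trivial. If all traces of $\rho$ were $\pm2$, its image in $\PGL(k)$ would be unipotent, and $\rho$ would be reducible by Kolchin's theorem. Finally, suppose that a matrix $X$ is invariant under conjugation by $\rho(\Gamma)$ up to multiplication by scalars, or up to addition of scalars. These scalars define a homomorphism from $\Gamma$ to $k^*$ or to $k$, which must be trivial. So $X$ is scalar by Schur's lemma. Hence the centralizer has a single point, and its Lie algebra $H^0(\Gamma,\mathfrak{pgl}_2)$ is zero.
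\end{proof}

Conditions (1) and (3) will be used only through the next lemma.

\begin{lemma}\label{lem:finite}
Over any algebraically closed field, $\Gamma$ has finitely many conjugacy classes of irreducible $\SL$-representations. In characteristic $0$, their traces are algebraic integers.
\end{lemma}
\begin{proof}
Recall that an irreducible representation is determined up to conjugacy by its traces. Under (3), the commutative ring $\Sk_{-1}(M,\Z)$ is finite over $\Z$. Each representation $\rho$ defines a ring homomorphism on it, sending a knot $K$ to $-\tr\rho(K)$, and both claims follow.

If one of the claims fails, then $\Gamma$ has a representation over a discretely valued field with a non-integral trace. It then acts on a tree without a global fixed point \cite{Ser}, so (1) fails by \cite{CS}.
\end{proof}

For a compact connected manifold $Y$, the group $\PGL$ acts freely on the $\Z$-scheme of absolutely irreducible $\SL$-representations of $\pi_1(Y)$. The quotient $\Xirr(Y)$ is separated and of finite type over $\Z$, and the quotient map is a principal bundle \cite{Nak}.

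\begin{proposition}\label{prop:length}
For every algebraically closed field $k$, the scheme $\Xirr(M)_k$ is finite of length $d(M)-1$.
\end{proposition}
\begin{proof}
Since $H^1(M,\C)=0$, the trivial character is a reduced isolated point of $\X(M)$. So the statement holds in characteristic $0$. It remains to show that $\Xirr(M)$ becomes finite and flat over the ring $W$ of Witt vectors of $\overline{\mathbb{F}}_p$, for every prime $p$.

The scheme $\Xirr(M)$ is the intersection of $\Xirr(H_1)$ and $\Xirr(H_2)$ in $\Xirr(\Sigma)$. The first two are smooth over $\Z$ of relative dimension $3g-3$. The third is smooth of relative dimension $6g-6$ at each point of the intersection, because there
$$H^2(\Sigma,\mathfrak{sl}_2)\simeq H^0(\Sigma,\mathfrak{pgl}_2)^*=0$$
by Lemma \ref{lem:perfect}. Hence $\Xirr(M)$ is locally defined in $\Xirr(H_1)$ by $3g-3$ equations. Its fibers are finite by Lemma \ref{lem:finite}, so these equations form a regular sequence in each fiber, and $\Xirr(M)$ is flat.

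As $W$ is henselian, $\Xirr(M)_W$ is the disjoint union of a finite $W$-scheme and a scheme with empty special fiber. To see that the latter is empty, take an irreducible representation $\rho$ over a finite extension of $\mathrm{Frac}(W)$. Its traces are integral, so it preserves a lattice. If its reduction were trivial, its image would lie in a principal congruence subgroup. Such a subgroup is residually nilpotent and $\Gamma$ is perfect, so $\rho$ would be trivial. The reduction is therefore irreducible, and gives a point of the special fiber to which $\rho$ specializes.
\end{proof}

\section{Stated skein algebras at a root of unity}
\label{sec:stated}
In this section and the next two, $k$ is an algebraically closed field, $\zeta\in k$ is a root of unity, $q=\zeta^2$, and $N$ is the order of $q^2$. We abbreviate $\Sk_\zeta(Y,k)$ to $\Sk_\zeta(Y)$.

\begin{lemma}\label{lem:grading}
If $\omega^4=1$, then $\Sk_\zeta(M)\simeq\Sk_{\omega\zeta}(M)$.
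\end{lemma}
\begin{proof}
For an oriented framed link $L$, let $|L|$ be its number of components and $w(L)$ the sum of the entries of its linking matrix. Modulo $4$, the integer $w(L)$ does not depend on the orientation. Give $L$ the degree $2|L|-w(L)\in\Z/4$, and give $A$ the degree $1$.

At a positive crossing of $L$, the oriented smoothing has $|L_0|=|L|\pm1$ and $w(L_0)=w(L)-1$. For the other smoothing, $(|L_\infty|,w(L_\infty))$ is congruent to $(|L|,w(L)-1)$ at a self-crossing, and to $(|L|-1,w(L)+1)$ otherwise. Negative crossings are symmetric. So the Kauffman relations are homogeneous, and multiplying each link by $\omega^{\deg L}$ gives the isomorphism.
\end{proof}

We may therefore assume that \emph{$\zeta^N=1$ when $N$ is odd}. We set $G=\SL$ if $N$ is odd, and $G=\PGL$ if $N$ is even.

\subsection{The quantum group}
Let $\cO$ be the quantum coordinate ring of $\SL$ over $k$, generated by $a,b,c,d$ with relations
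\begin{gather*}
ba=qab,\quad ca=qac,\quad db=qbd,\quad dc=qcd,\quad bc=cb,\\
ad-q^{-1}bc=da-qbc=1.
\end{gather*}
It is a Noetherian domain, with basis the monomials $a^ib^jc^l$ ($i\geq0$) and $b^jc^ld^i$ ($i>0$). Its finite-dimensional comodules form a ribbon category, in which the standard comodule $V$ satisfies the Kauffman relations. For a comodule $Y$, we write $Y^{\inv}$ for its largest trivial subcomodule. We call $Y$ \emph{acyclic} if the higher derived functors of $Y\mapsto Y^{\inv}$ vanish on it. A superscript $+$ denotes the kernel of a counit.

We use three standard facts; see \cite{PW,Don} for the representation theory and \cite{KT} for Hopf--Galois theory.

\begin{itemize}
\item[(Q1)] Let $B\subset\cO$ be spanned by the monomials in $a^N,b^N,c^N,d^N$, keeping only those of even degree if $N$ is even. It is a normal Hopf subalgebra isomorphic to $k[G]$. The dual $\fu$ of $\cO/\cO B^+$ is the small quantum group, generated by $E,F,K^{\pm1}$ (if $N=1$, then $\fu=k$). The extension $B\subset\cO$ is Hopf--Galois. Thus $\cO$ is a projective $B$-module of rank $r=\dim\fu$, and $\End_B(\cO)$ is generated by either regular action of $\fu$ together with multiplication by $\cO$ on the side opposite to $B$.

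For every comodule $Y$, the space $Y^{\fu}$ is a rational $G$-module, and $Y^{\inv}=(Y^{\fu})^G$. The $G$-modules have trivial double braiding with all comodules, and braid with each other by the usual flip. Their twist is trivial for $N$ even, and is the action of $-I$ for $N$ odd.
\item[(Q2)] The Steinberg module $\St$, the image of the Jones--Wenzl idempotent in $V^{\otimes(N-1)}$, is a projective $\fu$-module.
\item[(Q3)] Give $\cO$ the adjoint coaction. Then all tensor products of copies of $V$ and $\cO$ are acyclic.
\end{itemize}

For (Q3), recall that the degree filtration of $\cO$ has quotients $\nabla(n)\otimes\nabla(n)$, where the $\nabla(n)$ are the quantum symmetric powers of $V$. Tensor products of such comodules are again filtered by comodules $\nabla(n)$, and these are acyclic by Kempf vanishing.

\subsection{Stated skeins}
Let $Y$ be an oriented $3$-manifold with a marked interval in its boundary. We denote by $\st(Y)$ its stated, or internal, skein module. It is spanned by ribbon graphs colored by finite-dimensional comodules, whose ends lie on the interval and are labeled by vectors. It is a comodule. If $F$ is a disk with $n$ bands attached, marked on its boundary, then $\st(F)=\st(F\times[0,1])$ is an algebra.

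Let $\cB$ be the algebra of the annulus. It is Majid's transmutation of $\cO$: the matrix coefficient of $\xi\in X^*$ and $x\in X$ corresponds to an $X$-colored strand running through the band, with legs labeled $\xi$ and $x$. Its counit is induced by filling the hole of the annulus with a disk. We use the following properties.

\begin{itemize}
\item[(S1)] Each band of $F$ gives a copy of $\cB$ in $\st(F)$, and multiplying these copies in any order gives an isomorphism of comodules $\cB^{\otimes n}\simeq\st(F)$. If the bands are attached side by side, $\st(F)$ is their braided tensor product \cite{BBJ,CL,Hai}.
\item[(S2)] We have $\st(F)^{\inv}=\Sk_\zeta(F\times[0,1])$. Moreover $(\st(F)\otimes\st(F'))^{\inv}$ is spanned by links in the thickening of the boundary sum of $F$ and $F'$ \cite[Section 4]{CL}.
\item[(S3)] The graphs colored by $G$-modules span a central subalgebra $B^{\otimes n}$ of $\st(F)$, over which $\st(F)$ is projective of rank $r^n$. This subalgebra is the internal skein algebra of the symmetric category of $G$-modules, namely $k[\Hom(\pi_1(F),G)]$ with the conjugation action \cite{BBJ,GJS}.
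\end{itemize}

Property (S3) follows from (Q1) and (S1), and is the stated form of the Chebyshev--Frobenius map of Bonahon and Wong \cite{BW}. The identification in it is natural under embeddings. For $N$ odd, the sign of the twist is corrected by a spin structure, as in \cite{Bar}; we always use the one induced from $M$.

Let $\Sigma^\circ$ be $\Sigma$ with an open disk removed. We set
$$\cD=\st(\Sigma^\circ),\qquad \cA_i=\st(H_i),\qquad Z=k[\Hom(\pi_1(\Sigma^\circ),G)]\subset\cD.$$
Then $\cA_1$ is a left $\cD$-module and $\cA_2$ is a right $\cD$-module. Let $I_i\subset Z$ be the ideal of the smooth subvariety $L_i=\Hom(\pi_1(H_i),G)\simeq G^g$. Since $H_i$ is a thickened disk with $g$ bands, (S3) shows that $\cA_i$ is a projective $Z/I_i$-module of rank $r^g$, and that the annihilator of the empty skein in $Z$ is $I_i$. For a point $\rho$ with maximal ideal $\fm_\rho\subset Z$ and a $Z$-module $Y$, we write $Y(\rho)=Y/\fm_\rho Y$.

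The next lemma is a form of Alekseev's isomorphism \cite{Ale}.

\begin{lemma}\label{lem:matrix}
For $\rho\in L_1(k)$, the action map $\cD(\rho)\to\End_k(\cA_1(\rho))$ is an isomorphism. The analogous statement holds for $L_2$ and $\cA_2$.
\end{lemma}
\begin{proof}
Both sides have dimension $r^{2g}$, so it is enough to show that $\cD$ maps onto $\End_Z(\cA_1)$. We use two properties of the $R$-matrix.

First, view the double braiding of $V$ with a comodule $X$ as a $2\times2$ matrix of operators on $X$. Its entries come from $\fu$ and generate it. Indeed, one diagonal entry is $K^{\pm1}$, which has finite order, and the off-diagonal entries are $(q-q^{-1})E$ and $(q-q^{-1})F$ up to units and powers of $K$.

Second, the braiding of $V\otimes V$ with $X$ is an invertible $4\times4$ matrix over $\fu$. No square root of $K$ appears, because $V\otimes V$ has even weights.

Suppose $g=1$, so that $\cA_1=\cO$. A $V$-colored arc circling the left foot of the handle acts by the double braiding with the left leg. So the image of $\cD$ contains a regular action of $\fu$. A $V$-colored arc running over the handle acts by braiding its two legs past the left leg, and then multiplying by a matrix coefficient of $V$. By the second property we can undo the braiding. So the image contains all multiplications by $\cO$ on one side, and by (Q1) it contains $\End_B(\cO)$.

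In general, $\cA_1=\cO^{\otimes g}$. The two arcs of the $j$-th handle act by braiding their legs past the first $j-1$ factors, and then acting as above on the $j$-th factor. This braiding is an invertible matrix over $\End_B(\cO)^{\otimes(j-1)}$, because $\fu$ acts $B$-linearly. By induction on $j$, the image of $\cD$ contains $\End_B(\cO)^{\otimes g}$.

Being central, $Z$ acts through the commutant $B^{\otimes g}$ of this algebra. Applying $Z$ to the empty skein shows that it maps onto $B^{\otimes g}$. Hence $\End_B(\cO)^{\otimes g}=\End_Z(\cA_1)$. The case of $\cA_2$ follows by reversing the orientation.
\end{proof}

\subsection{Handle slides}
When $2$-handles are attached to a $3$-manifold, its skein module is divided by the handle slide relations \cite{HP}. Hence $\Sk_\zeta(H_1)$ and $\Sk_\zeta(H_2)$ are the quotients of the skein algebra $\Sk_\zeta(\Sigma)$ by a left and a right ideal, and $\Sk_\zeta(M)$ is its quotient by their sum. In other words,
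\begin{equation}\label{eq:heegaard}
\Sk_\zeta(M)=\Sk_\zeta(H_2)\otimes_{\Sk_\zeta(\Sigma)}\Sk_\zeta(H_1).
\end{equation}

We need a second presentation. Let $\cB_2\subset\cD$ be the subalgebra given by $g$ bands that follow a system of meridians of $H_2$. By (S2), the space $(\cB_2\otimes\cA_1)^{\inv}$ is spanned by links. The action on $\cA_1$ sends such a link to its image in $H_1$. The counit of $\cB_2$ sends it to the link obtained by sliding its strands off the bands, across the meridian disks of $H_2$. The two results are isotopic in $M$, and every handle slide arises in this way. Since $\cB_2=k\oplus\cB_2^+$, we get
\begin{equation}\label{eq:slides}
\Sk_\zeta(M)=\mathrm{coker}\left((\cB_2^+\otimes\cA_1)^{\inv}\ra\cA_1^{\inv}\right).
\end{equation}

The algebra $Z^G$ is central in $\cD^{\inv}=\Sk_\zeta(\Sigma^\circ)$, and both presentations are $Z^G$-linear. By \eqref{eq:heegaard}, the ideal $I_1^G+I_2^G$ annihilates $\Sk_\zeta(M)$. Since $G$ is geometrically reductive, the zero set of this ideal is the image of $L_1\cap L_2=\Hom(\Gamma,G)$ in $\mathrm{Spec}\,Z^G$. By Lemmas \ref{lem:perfect} and \ref{lem:finite}, this image is finite, and consists of the trivial character $\chi_0$ and the points of $\Xirr(M)_k$. So $\Sk_\zeta(M)$ is the sum of its localizations:
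\begin{equation}\label{eq:decomposition}
\Sk_\zeta(M)=\Sk_\zeta(M)_{\chi_0}\oplus\bigoplus_{\chi\in\Xirr(M)(k)}\Sk_\zeta(M)_\chi.
\end{equation}

\section{The case of irreducible characters}
\label{sec:irreducible}
In this section we fix an irreducible representation $\rho$ of $\Gamma$, with character $\chi$ and maximal ideal $\fm_\chi\subset Z^G$. We will prove:

\begin{proposition}\label{prop:irreducible}
The module $\Sk_\zeta(M)_\chi$ is isomorphic to the local ring of $\Xirr(M)_k$ at $\chi$.
\end{proposition}

The difficulty is that taking invariants is not an exact functor. We first show that it becomes exact near $\chi$. By an \emph{equivariant module} we mean a $\cD$-module in the category of comodules with even weights.

\begin{lemma}\label{lem:descent}
The functor $Y\mapsto(Y^{\inv})_\chi$ is exact on equivariant modules, and sends finitely generated ones to finitely generated $(Z^G)_\chi$-modules. Moreover, the natural map
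$$Y^{\inv}/\fm_\chi Y^{\inv}\ra Y(\rho)^{\fu}$$
is an isomorphism.
\end{lemma}
\begin{proof}
We treat left modules; right modules are similar.

\emph{Step 1: invariants under $\fu$.} By Lemma \ref{lem:perfect}, there is a knot $J$ in the thickening of $\Sigma^\circ$ such that the function $t=\tr(J)^2-4\in Z^G$ does not vanish at $\rho$. A colored knot depends only on the class of its color in the Grothendieck ring. Let $T_n$ and $S_n$ be the Chebyshev polynomials of the first and second kind, normalized by $T_1=S_1=x$, $T_0=2$ and $S_0=1$. Then $t$ is the knot $J$ colored by $T_N([V])^2-4$. Since
$$T_N(x)^2-4=(x^2-4)S_{N-1}(x)^2,$$
it is a linear combination of $J$ colored by $\St^{\otimes2}$ and of $J$ colored by $V^{\otimes2}\otimes\St^{\otimes2}$.

Cutting $J$ at the marking shows that $J$ colored by $X$ is the image of an invariant vector under a comodule map $X^*\otimes X\to\cD$. For our two colors, $X^*\otimes X$ is a projective $\fu$-module by (Q2). Let $\lambda\in\fu$ be a non-zero left integral. In a projective $\fu$-module, every invariant vector lies in the image of $\lambda$. Hence $t=\lambda\cdot e$ for some $e\in\cD$.

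Now let $Y\to Y'$ be a surjection of $\fu$-equivariant $\cD$-modules, and let $y\in Y$ lift a $\fu$-invariant element $y'$. Then $\lambda\cdot(ey)$ is $\fu$-invariant and maps to $(\lambda\cdot e)y'=ty'$. So $Y\mapsto Y^{\fu}[t^{-1}]$ is exact. Generators of $\fm_\rho$ give an exact sequence $Y^{\oplus s}\to Y\to Y(\rho)\to0$, from which we deduce that $Y^{\fu}(\rho)=Y(\rho)^{\fu}$.

\emph{Step 2: invariants under $G$.} Since $Y$ has even weights, $G$ acts on $Y^{\fu}$ through $\PGL$. The orbit of $\rho$ in $\mathrm{Spec}\,Z$ is closed, and its stabilizer in $\PGL$ is trivial as a scheme, by Lemma \ref{lem:perfect}. So $\mathrm{Spec}\,Z\to\mathrm{Spec}\,Z^G$ is a principal $\PGL$-bundle over a neighborhood of $\chi$ \cite[Proposition 0.9]{GIT}. By descent, over this neighborhood the functor of $G$-invariants is exact on equivariant $Z$-modules, preserves finite generation, and identifies the fiber at $\rho$ with the fiber at $\chi$. We apply this to $Y^{\fu}$, which is finitely generated over $Z$ whenever $Y$ is finitely generated over $\cD$.
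\end{proof}

\begin{lemma}\label{lem:azumaya}
Let $W_i=\Sk_\zeta(H_i)/\fm_\chi\Sk_\zeta(H_i)$. Then $\Sk_\zeta(\Sigma)/\fm_\chi\Sk_\zeta(\Sigma)$ is a matrix algebra over $k$, with simple left module $W_1$ and simple right module $W_2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:descent}, we have $W_1=\cA_1(\rho)^{\fu}$. This space is non-zero, since it contains the empty skein.

A collar of $\partial\Sigma^\circ$ gives a homomorphism $\mu:\cB\to\cD$. Consider the equivariant left module $Q=\cD/\cD\mu(\cB^+)$. As in the proof of \eqref{eq:slides}, the image of $(\cD\otimes\cB^+)^{\inv}$ in $\cD^{\inv}$ is spanned by differences of links related by slides across the disk $\Sigma\setminus\Sigma^\circ$. This image vanishes in $\Sk_\zeta(\Sigma)$. By the exactness in Lemma \ref{lem:descent}, the algebra $\Sk_\zeta(\Sigma)_\chi$ is therefore a quotient of $(Q^{\inv})_\chi$.

An arc in the collar encircles all the legs of a skein in $H_1$, so it acts on $\cA_1$ by the double braiding. By the first property in the proof of Lemma \ref{lem:matrix}, $\mu(\cB^+)$ and $\fu^+$ have the same image in $\End_k(\cA_1(\rho))$. The common kernel of these operators is $W_1$. So Lemma \ref{lem:matrix} shows that restriction to $W_1$ is an isomorphism of $\fu$-modules
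$$Q(\rho)\simeq\Hom_k(W_1,\cA_1(\rho)).$$
Taking invariants and using Lemma \ref{lem:descent} again, the action on $W_1$ gives an isomorphism
$$Q^{\inv}/\fm_\chi Q^{\inv}\simeq\End_k(W_1).$$
This isomorphism factors through the quotient $\Sk_\zeta(\Sigma)/\fm_\chi\Sk_\zeta(\Sigma)$, which must then be $\End_k(W_1)$. The argument for $W_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irreducible}]
Let $R$ be the completion of $Z^G$ at $\chi$. By Lemma \ref{lem:descent}, the completion of $\Sk_\zeta(\Sigma)$ is a finite $R$-algebra. By Lemma \ref{lem:azumaya} and lifting of matrix units, it is a matrix algebra over some $R$-algebra $R'$ with $R'/\fm_\chi R'=k$. By Nakayama's lemma, $R'$ is a quotient of $R$.

Under Morita equivalence, the completion of $\Sk_\zeta(H_i)$ corresponds to a finitely generated $R'$-module, which is cyclic because $W_i$ is simple. Its annihilator in $R$ is $I_i^GR$, as one sees on the empty link. So this module is $R/I_i^GR$, and \eqref{eq:heegaard} gives
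$$\Sk_\zeta(M)_\chi\simeq R/(I_1^G+I_2^G)R.$$
By descent along the principal bundle, this is the local ring of $(L_1\cap L_2)/\PGL$ at $\chi$. We conclude by Lemma \ref{lem:perfect}(a).
\end{proof}

\section{The case of the trivial character}
\label{sec:trivial}
At $\chi_0$, the function $t$ of Lemma \ref{lem:descent} vanishes and the stabilizer is all of $\PGL$, so both steps of that proof fail. We will use a finite resolution instead to prove:

\begin{proposition}\label{prop:trivial}
The space $\Sk_\zeta(M)_{\chi_0}$ has dimension $1$.
\end{proposition}

The resolution is provided by the next lemma, which we prove at the end of the section.

\begin{lemma}\label{lem:resolution}
There is an exact sequence of right $\cB$-modules in the category of comodules
$$0\ra\cB\ra V^{\otimes2}\otimes\cB\ra V^{\otimes2}\otimes\cB\ra\cB\ra k\ra0,$$
in which the map to $k$ is the counit.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:trivial}]
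The algebra $\cB_2$ is the braided tensor product of $g$ copies of $\cB$. The tensor product of $g$ copies of Lemma \ref{lem:resolution} is a finite resolution of $k$ by free right $\cB_2$-modules $X_j\otimes\cB_2$. Here $X_0=k$, each $X_j$ is a sum of tensor powers of $V$, and the differentials are comodule maps. Tensoring with $\cA_1$ over $\cB_2$, we obtain a finite complex $P$ of comodules, with $Z$-linear differentials and with terms
$$P_j=X_j\otimes\cA_1.$$
These terms are acyclic by (Q3). By (S1), the algebra $\cD$ is a free left $\cB_2$-module and $k\otimes_{\cB_2}\cD=\cA_2$. Therefore
$$H_j(P)=\Tor_j^{\cB_2}(k,\cA_1)=\Tor_j^{\cD}(\cA_2,\cA_1).$$

These are finitely generated $Z$-modules supported on $L_1\cap L_2$. By Lemma \ref{lem:perfect}, the only point of $L_1\cap L_2$ above $\chi_0$ is the trivial representation $\rho_0$. Let $\widehat Z$ be the completion of $Z$ at $\rho_0$. The completion of $\cD$ is a free $\widehat Z$-module, and by Lemma \ref{lem:matrix} it is a matrix algebra over $\widehat Z$. The same lemma shows that the completion of $\cA_i$ corresponds, under Morita equivalence, to $\widehat Z/I_i\widehat Z$. So the completion of $H_j(P)$ at $\rho_0$ is
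$$\Tor_j^{\widehat Z}\bigl(\widehat Z/I_2\widehat Z,\widehat Z/I_1\widehat Z\bigr).$$

Since $M$ is a homology sphere, we have
$$H^1(\Sigma^\circ,\Z)=H^1(H_1,\Z)\oplus H^1(H_2,\Z).$$
Tensoring with the Lie algebra of $G$ shows that $L_1$ and $L_2$ have complementary tangent spaces at $\rho_0$. So the above group is $k$ for $j=0$ and vanishes for $j>0$.

Now localize $P$ at $\chi_0$. This inverts only central invariant elements, so the terms remain acyclic comodules. We have shown that $P_{\chi_0}$ is a finite resolution of a one-dimensional comodule, which is necessarily trivial. A quotient of an acyclic comodule by an acyclic subcomodule is acyclic. Starting from the left end of the complex, we see that the images of all the differentials are acyclic. So the resolution stays exact after taking invariants, and
$$H_0(P^{\inv})_{\chi_0}\ra H_0(P)_{\chi_0}=k$$
is an isomorphism.

Finally, the differential $P_1\to P_0$ factors through $\cB_2^+\otimes\cA_1$, and its image is $\cB_2^+\cA_1$. By \eqref{eq:slides}, the last isomorphism therefore factors through a surjection onto $\Sk_\zeta(M)_{\chi_0}$. This proves the proposition.
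\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:resolution}]
Right modules over the transmutation $\cB$ in the category of comodules are the same as Yetter--Drinfeld modules over $\cO$, compatibly with the forgetful functors to comodules \cite{Maj}. Thus free objects correspond to each other, and so do the trivial ones. It is therefore enough to resolve $k$ by the free Yetter--Drinfeld modules on $k$, $V^*\otimes V$, $V^*\otimes V$ and $k$.

Bichon \cite[Section 5]{Bic} constructs such a complex. As a complex of right $\cO$-modules it is
$$0\ra\cO\xrightarrow{\ \phi_1\ }\cO^4\xrightarrow{\ \phi_2\ }\cO^4\xrightarrow{\ \phi_3\ }\cO\ra k\ra0,$$
where $\phi_3=(a-1,\ b,\ c,\ d-1)$ and
$$\phi_2=\begin{pmatrix}1&b&0&d\\0&1-q^{-1}a&0&-q^{-1}c\\-qb&0&1-qd&0\\a&0&c&1\end{pmatrix},\qquad
\phi_1=\begin{pmatrix}qd-q^{-1}\\-c\\-b\\q^{-1}a-q\end{pmatrix}.$$
That these are comodule maps forming a complex amounts to identities over $\Z[q^{\pm1}]$, so it holds over $k$. We check that exactness also holds in every characteristic.

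The image of $\phi_3$ is $\cO^+$. The monomial basis shows that $b,c$ is a regular sequence of commuting normal elements, with $\cO/(b,c)=k[a^{\pm1}]$.

Let $v_1,\dots,v_4$ be the columns of $\phi_2$. Modulo $v_4\cO$, an element of $\ker\phi_3$ has last coordinate $0$. Its first coordinate then lies in $b\cO+c\cO$, as we see by reducing modulo $(b,c)$. It follows that it is a combination of
$$s_1=(b,1-q^{-1}a,0,0),\qquad s_2=(c,0,1-q^{-1}a,0),\qquad s_3=(0,c,-b,0).$$
These three vectors are in the image of $\phi_2$, since
\begin{gather*}
s_1=v_2,\qquad qs_3=v_1-v_4a+qs_1c,\\
qs_2=-(v_3-v_4c)a-q^2s_1c^2+q^2s_3c.
\end{gather*}
So $\ker\phi_3=\mathrm{im}\,\phi_2$.

Counting ranks over the skew field of fractions of $\cO$, every element of $\ker\phi_2$ has the form $\phi_1w$ with $w$ in that field. Then $bw$ and $cw$ belong to $\cO$. From $c(bw)=b(cw)$ and regularity we get $bw\in b\cO$, that is, $w\in\cO$. So $\ker\phi_2=\mathrm{im}\,\phi_1$. Lastly, $\phi_1$ is injective because $\cO$ is a domain.
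\end{proof}

\section{Freeness of the skein module}
\label{sec:proofs}
In this section we combine the local computations and pass from fields to $\Z[A^{\pm1}]$.

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
We may assume that $k$ is algebraically closed and, by Lemma \ref{lem:grading}, that $\zeta$ is normalized as in Section \ref{sec:stated}. By \eqref{eq:decomposition} and Propositions \ref{prop:irreducible} and \ref{prop:trivial}, the dimension of $\Sk_\zeta(M,k)$ is one more than the length of $\Xirr(M)_k$. By Proposition \ref{prop:length}, it equals $d(M)$.
\end{proof}

\begin{lemma}\label{lem:dvr}
Let $R$ be the ring of integers of a finite extension of $\Q_p$, and let $\xi\in R$ be a root of unity. Then $\Sk_\xi(M,R)$ is a free $R$-module of rank $d(M)$.
\end{lemma}
\begin{proof}
Write $S=\Sk_\xi(M,R)$. By Theorem \ref{thm:dimension}, its generic and special fibers both have dimension $d(M)$. So we only need to show that $S$ is finitely generated.

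By Abdiel and Frohman \cite{AF} (see also \cite[Theorem 3.6]{Det26}), there are simple closed curves $J_1,\dots,J_s$ on $\Sigma$ such that the products $J_1^{n_1}\cdots J_s^{n_s}$ span the skein algebra of $\Sigma$ over $\Z[A^{\pm1}]$. Let $N$ be the order of $\xi^4$ and let $t_j=T_{2N}(J_j)$. The $t_j$ are central at $A=\xi$ \cite{BW}, and $T_{2N}$ is monic. Hence $S$ is a finitely generated module over $R[t_1,\dots,t_s]$.

Over an algebraic closure of the fraction field, $t_j$ acts as the function $\tr(J_j)^2-2\in Z^G$. The normalization of Lemma \ref{lem:grading} does not affect this action, because adding an even number of parallel copies of a knot does not change the degree of a link. By \eqref{eq:decomposition} and Lemma \ref{lem:finite}, the eigenvalues of $t_j$ are algebraic integers.

Let $S'$ be the $R$-torsion submodule of $S$. Then $S/S'$ is killed by a monic polynomial in each $t_j$, so it is finitely generated over $R$. The module $S'$ is finitely generated over $R[t_1,\dots,t_s]$ and is killed by a power of $p$. Its support is thus contained in the support of the special fiber of $S$, which is a finite set of closed points. So $S'$ has finite length over $R$.
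\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:completion}]
The residue field of $\fm$ is a finite field of some characteristic $p$. Let $W$ be its ring of Witt vectors, and let $\xi_0\in W$ be the root of unity of order prime to $p$ that lifts $A$. The completion of $\Z[A^{\pm1}]$ at $\fm$ is $\Lambda=W[[A-\xi_0]]$.

Let $\widehat\Sk$ be the completion of $\Sk(M)$. By Theorem \ref{thm:dimension} and completeness, there is a surjection $\Lambda^{d(M)}\to\widehat\Sk$. We show that it is injective.

Let $\xi$ be the product of $\xi_0$ and a root of unity of $p$-power order, and let $R=W[\xi]$, a $\Lambda$-algebra through $A\mapsto\xi$. The module $\widehat\Sk\otimes_\Lambda R$ is the $p$-adic completion of $\Sk_\xi(M,R)$. By Lemma \ref{lem:dvr}, it is free of rank $d(M)$. So the coordinates of any element of the kernel vanish at $A=\xi$. There are infinitely many such $\xi$, whereas a non-zero element of $\Lambda$ has finitely many zeros in the disk $|A-\xi_0|<1$, by Weierstrass preparation. Hence the kernel is zero.

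The last assertion of the theorem follows, because $\Z[A^{\pm1}]$ embeds in the domain $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Suppose that $\Sk(M)$ is finitely generated. By Theorem \ref{thm:completion} and faithful flatness of completion, its localization at every maximal ideal is free of rank $d(M)$. So $\Sk(M)$ is projective of rank $d(M)$. Finitely generated projective modules over $\Z[A^{\pm1}]$ are free \cite{Swa}.

Conversely, the skein module of any closed oriented $3$-manifold is finite dimensional over $\Q(A)$ \cite{BD25}. So if $\Sk(M)$ is free, it has finite rank.
\end{proof}

\begin{remark}
The main obstacle to treating other closed manifolds lies in Proposition \ref{prop:trivial}. If the characteristic of $k$ divides the order of $H_1(M,\Z)$, then $L_1$ and $L_2$ are not transverse at the trivial representation. They meet along a positive dimensional set of unipotent representations, and the complex $P$ has higher homology there.
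\end{remark}

\end{document}
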